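\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Tame}{\mathcal{T}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\df}[1]{{\bf\emph{#1}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Limit-periodic translational tilings in every dimension}
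\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{52C22, 52C23, 37A44}
\keywords{tiling, limit-periodicity, multiple recurrence}

\begin{abstract}
The periodic tiling conjecture predicted that a finite set which tiles $\Z^d$ by translations can also tile it periodically. This is true for $d\le 2$ and false in high dimensions. We prove that the conjecture holds \emph{in the limit} in every dimension: each tile $F$ of $\Z^d$ has a tiling that can be approximated in density by periodic sets. More precisely, $F$ tiles $\Z^d$ if and only if it tiles $\prod_{p\mid |F|}\Z_p^d$ measurably. In particular, every tile has a tiling with pure point diffraction. Limit-periodic solutions also exist for multiple tilings, for tilings of any finitely generated abelian group, and for tilings of $\R^d$ by axis-parallel polyhedral sets with rational vertices. These results follow from a strengthening of the Furstenberg--Katznelson theorem in which the dilation factor lies in a prescribed residue class.
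\end{abstract}

\maketitle

\section{Introduction}

A finite set $F\subset\Z^d$ \df{tiles $\Z^d$ by translations} if for some $A\subseteq\Z^d$ the sets $F+a$, $a\in A$, form a partition of $\Z^d$. In this case we write $F\oplus A=\Z^d$ and call $F$ a \df{tile} and $A$ a \df{tiling}. Tilings of $\R^d$ by a bounded measurable set are defined in the same way, up to null sets. A set is \df{periodic} if it is invariant under a lattice, and \df{quasi-periodic} if it is a finite disjoint union of periodic sets. A set $A\subseteq\Z^d$ is \df{limit-periodic} (in the sense of Besicovitch) if for every $\epsilon>0$ there is a periodic $P\subseteq \Z^d$ with
\[
\limsup_{n\to\infty}\frac{|(A\triangle P)\cap[-n,n]^d|}{(2n+1)^d}<\epsilon .
\]
A finite coloring is limit-periodic if all its color classes are.

According to the \df{periodic tiling conjecture} (\df{PTC}) \cite{GS,LW}, every tile should have a periodic tiling. This is so in $\Z$ \cite{N}, in $\R$ \cite{LW} and in $\Z^2$ \cite{B,GT1}. In $\R^2$, de Dios Pont, Greb\'ik, Greenfeld and Madrid proved it for rational polygonal sets \cite{DGGM1}, and they obtained quasi-periodic tilings for axis-parallel polygonal tiles with arbitrary vertices \cite{DGGM2}. Statements of this kind do not survive in higher dimensions. Greenfeld and Tao disproved PTC for large $d$ \cite{GT2} and showed that tileability is undecidable \cite{GT3}. Recent preprints announce both phenomena in dimension three \cite{O,DL}. As quasi-periodic subsets of $\Z^d$ are periodic, quasi-periodicity fails as well.

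This leaves open how wild a single tile can be; see the survey \cite{G}. The counterexample in \cite{GT2} forces a $2$-adic hierarchy, which is aperiodic but still highly ordered. The known structure theorems for general $d$ write a tiling as a sum of bounded singly periodic functions \cite{KS,GT1}. They do not exclude a tile all of whose tilings are disordered, for instance in the sense of having a continuous diffraction component. In this paper we show that there is no such tile in any dimension.

\subsection{Main results}
For $q\ge1$ let $\Z_q=\prod_{p\mid q}\Z_p$ be the ring of $q$-adic integers, with its Haar measure. The \df{diffraction measure} of $A\subseteq\Z^d$ is the measure on $(\R/\Z)^d$ whose Fourier coefficient at $h$ is the density of $A\cap(A-h)$.

\begin{theorem}[Limit-periodic tilings]\label{thm:tiling}
Let $d\ge1$, let $F$ be a tile of $\Z^d$, and set $q=|F|$. There is a Borel set $E\subseteq\Z_q^d$ such that $F\oplus E=\Z_q^d$ up to null sets. For almost every $z\in\Z_q^d$, the set
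\[
A_z=\{s\in\Z^d: z+s\in E\}
\]
is a limit-periodic tiling of $\Z^d$ by $F$. Its diffraction measure is purely atomic and is carried by $\Z[1/q]^d/\Z^d$.
\end{theorem}

Thus tiling $\Z^d$ is equivalent to tiling $\Z_q^d$ measurably. A clopen $E$ would give a periodic tiling, so by \cite{GT2} ``Borel'' cannot be replaced by ``clopen''.

The conclusion extends to systems of linear equations. A subset of $\Z^d\times G_0$, with $G_0$ finite, is called limit-periodic if all its slices over $G_0$ are.

\begin{theorem}\label{thm:systems}
Let $G$ be a finitely generated abelian group. For $1\le j\le J$, let $f_j\colon G\to\Z$ be finitely supported and let $g_j\colon G\to\Z$ be periodic. If some $A\subseteq G$ satisfies $f_j*1_A=g_j$ for all $j$, then so does some limit-periodic $A\subseteq G$.
\end{theorem}

This covers tilings of any level, tilings of periodic sets, and common tilings by several tiles. It also applies to Euclidean tiles.

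\begin{corollary}\label{cor:euclid}
Let $\Omega$ be a bounded measurable tile of $\R^d$. Suppose that $\Omega$ is a finite union of axis-parallel boxes with rational vertices, or that some tiling by $\Omega$ is contained in a lattice. Then some tiling by $\Omega$ is a limit-periodic subset of a lattice.
\end{corollary}

The only property of tilings that we use is the dilation lemma \cite{Ti,B,GT1}, which says that a tiling by $F$ is also a tiling by $rF$ whenever $r\equiv1\pmod{|F|}$. What remains is a statement about arbitrary colorings.

\begin{theorem}\label{thm:coloring}
Let $\chi\colon\Z^d\to\Sigma$ be a finite coloring and let $q\ge1$. There is a Borel map $\hat\chi\colon\Z_q^d\to\Sigma$ with the following property. For almost every $z$ and every finite $S\subset\Z^d$, there are $x\in\Z^d$ and a positive integer $r\equiv1\pmod q$ such that
\[
\hat\chi(z+s)=\chi(x+rs)\quad\text{for all }s\in S.
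\]
\end{theorem}

We deduce Theorem~\ref{thm:coloring} from the following recurrence theorem, whose proof occupies most of the paper.

\begin{theorem}\label{thm:recurrence}
Let $(T^s)_{s\in\Z^d}$ be a measure-preserving action on a standard probability space $(X,\mu)$ and let $q\ge1$. There are a probability space $\Theta$ and a measure-preserving map $\pi\colon\Theta\times\Z_q^d\to X$ with the following property. If $S\subset\Z^d$ is finite, the sets $E_s\subseteq X$ are measurable, and
\[
\{(\theta,z):\pi(\theta,z+s)\in E_s\text{ for all }s\in S\}
\]
has positive measure, then $\mu\bigl(\bigcap_{s\in S}T^{-rs}E_s\bigr)>0$ for some positive integer $r\equiv1\pmod q$.
\end{theorem}

For $q=1$ the ring $\Z_q$ is trivial, and Theorems~\ref{thm:coloring} and~\ref{thm:recurrence} become Gallai's theorem and the Furstenberg--Katznelson multiple recurrence theorem \cite{FK}. Our proof uses neither. For $q>1$ one can no longer ask for constant patterns, and the theorems say that $q$-adic structure is the only obstruction. For a single transformation, related results on differences in a residue class were derived from the theory of nilsystems in \cite{Fr,GHSWY}.

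To prove Theorem~\ref{thm:recurrence} we introduce \df{zooms}. These are measure-preserving maps between systems that respect patterns up to dilation. A function is \df{tame} if zooming can always turn it into a limit of periodic functions, and we must show that every function is tame. We prove by induction on $c$ that functions which are polynomial along a subgroup of corank $c$ are tame.

The difficulty is that a pattern in $\Z^d$ involves many linearly dependent directions. We do not classify the resulting characteristic factors. Instead we reduce each new correlation to a linear equation with a tame right-hand side (Section~\ref{sec:independence}). A zoom moves the right-hand side to an odometer, where the equation can be solved (Section~\ref{sec:linear}). Sections~\ref{sec:invariant} and~\ref{sec:poly} then close the induction.

Several of the tools are due to others. Combining the dilation lemma with invariant measures is Bhattacharya's idea \cite{B}. Sated extensions, and the use of measurable cohomology for partial difference equations, are Austin's \cite{A1,A2}. The Mackey group argument in Section~\ref{sec:independence} follows the pattern of \cite{FW,HK,Zi}. Obtaining recurrence in one dimension from a stronger statement in a lower dimension goes back to Ajtai and Szemer\'edi \cite{AS}. We also use the concatenation theorem of Tao and Ziegler \cite{TZ}.

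\begin{remark}[Scope of the argument]
The proof gives no rate of approximation. We do not show that $E$ in Theorem~\ref{thm:tiling} can be taken open. Corollary~\ref{cor:euclid} does not cover general polyhedral sets with irrational vertices, for which no dilation lemma is available to us.
\end{remark}

\section{Definitions and notation}\label{sec:notation}

We fix our conventions and prove two small lemmas.

{\bf Groups.}
Throughout, $\Gamma$ is a free abelian group of finite rank. The \df{corank} of a subgroup $V\le\Gamma$ is the rank of $\Gamma/V$, and $V$ is \df{primitive} if $\Gamma/V$ is torsion-free. We write $\T=\R/\Z$ and $e(t)=e^{2\pi it}$. The symbol $\E_{h\in H}$ denotes the limit of averages along a F\o lner sequence of $H$.

{\bf Systems.}
A \df{$\Gamma$-system} is a standard probability space $(X,\mu)$ with a measure-preserving action $(T^s)_{s\in\Gamma}$. It need not be ergodic. Null sets are ignored, factors are identified with invariant $\sigma$-algebras, and functions are identified with their pull-backs under measure-preserving maps. We put $T^sf=f\circ T^s$ and write $\I(V)$ for the factor of $V$-invariant sets. A measurable map is \df{rational} if it is measurable with respect to $\bigvee_{m\ge1}\I(m\Gamma)$.

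{\bf Polynomials.}
Let $\Delta_s=T^s-1$, and let $\fa_V\subseteq\Z[\Gamma]$ be the ideal generated by the $\Delta_v$, $v\in V$. Thus $\fa_{V+V'}=\fa_V+\fa_{V'}$. A function $\phi\colon X\to\T$ has \df{degree at most $k$ along $V$} if $\fa_V^{k+1}\phi=0$. It is \df{polynomial along $V$} if this holds for some $k$. If the degree is at most $k$, then $\Delta_{v_1}\cdots\Delta_{v_k}\phi$ is $V$-invariant and multilinear in $v_1,\dots,v_k\in V$.

{\bf Odometers.}
Let $K=\prod_p\Z_p$ and $Z=K\otimes\Gamma$, on which $\Gamma$ acts by translation. On $\Theta\times Z$, where $\Theta$ is a standard probability space, $\Gamma$ acts on the second coordinate only. Every function on such a system is rational.

\begin{lemma}\label{lem:odometer}
The extension $X\times Z$ of a system $X$ has a factor of the form $\Theta\times Z$ through which all rational functions on $X$ factor.
\end{lemma}
\begin{proof}
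Let $\Theta$ be the invariant factor of $X\times Z$. It is independent of $Z$ because $Z$ is uniquely ergodic. Let $f$ be $m\Gamma$-invariant. For $a\in Z/mZ$ put $F_a(x,z)=f(T^sx)$, where $s\in\Gamma$ satisfies $z+s\in a$. Then $F_a$ is invariant, and $f=F_a$ on $\{z\in a\}$.
\end{proof}

{\bf Couplings.}
A \df{coupling} of countably many standard probability spaces $(X_i,\mu_i)$ is a probability measure on $\prod_iX_i$ with marginals $\mu_i$. A \df{box} is a finite intersection of events $\{x_i\in E_i\}$ with $E_i$ measurable. Convergence of measures means convergence on every box.

Suppose that the marginals of a net of probability measures converge to the $\mu_i$ on every measurable set. Then a subnet converges to a coupling. Indeed, a finitely additive limit with these marginals is countably additive \cite[\S454]{Fre}. In particular the couplings form a compact convex set.

A \df{closed relation} is a condition $(f_1(x_{i_1}),\dots,f_k(x_{i_k}))\in C$, where the $f_j$ are measurable maps to compact metric spaces and $C$ is closed. The set where it fails is a countable union of boxes. Hence closed relations that hold almost surely pass to limits.

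\begin{lemma}[Selection]\label{lem:selection}
Let $A,B$ be compact metric spaces, let $C\subseteq(A\times B)^\Gamma$ be closed and shift-invariant, and let $b\colon X\to B$ be measurable. Suppose that for almost every $x$, the array $(b(T^sx))_s$ is the second component of a point of $C$. Then on some extension of $X$ there is an $A$-valued function $a$ with $(T^sa,T^sb)_s\in C$.
\end{lemma}
\begin{proof}
The law of $(b(T^sx))_s$ lifts to a measure on $C$, and by averaging to an invariant one. Take its relatively independent joining with $X$ over $B^\Gamma$.
\end{proof}

\section{Zooms and tame functions}\label{sec:zooms}

From now on we fix $q\ge1$ and the multiplicative semigroup $R=\{1,1+q,1+2q,\dots\}$. In this section we set up the induction.

\begin{definition}[Zoom]
A family $(E_s)_{s\in S}$ of measurable subsets of a system $X$, indexed by a finite set $S\subset\Gamma$, is \df{forbidden} if
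\[
\mu\Bigl(\bigcap_{s\in S}T^{-rs}E_s\Bigr)=0\quad\text{for every }r\in R.
\]
A \df{zoom} of $X$ is a system $X'$ with a measure-preserving map $\pi\colon X'\to X$ such that $\bigcap_{s}T^{-s}\pi^{-1}E_s$ is null for every forbidden family. The map $\pi$ need not be equivariant.
\end{definition}

Extensions are zooms. A forbidden family stays forbidden when $E_s$ is moved to the position $rs$, $r\in R$. So zooms pull back forbidden families to forbidden families, and a zoom of a zoom is a zoom.

Suppose that a closed relation $(T^{rs_1}f_1,\dots,T^{rs_k}f_k)\in C$ holds on $X$ for every $r\in R$. Then it holds with $r=1$ on every zoom. We refer to this as \df{persistence}. For example, $V$-invariance, degree at most $k$ along $V$, and rationality all persist.

\begin{definition}[Tame functions]
A measurable map $f$ from $X$ to a standard Borel space is \df{tame} if every zoom of $X$ has a zoom on which $f$ is rational.
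\end{definition}

Our goal is the following.

\begin{theorem}\label{thm:tame}
Every measurable map on every system is tame.
\end{theorem}

For $c,k\ge0$ consider the statement
\begin{quote}
$\PP(c,k)$: for every $\Gamma$ and every $V\le\Gamma$ of corank at most $c$, every $\T$-valued function of degree at most $k$ along $V$, on any $\Gamma$-system, is tame.
\end{quote}
Let $\PP(c)$ mean that $\PP(c,k)$ holds for all $k$. The statement $\PP(-1)$ is vacuous. Theorem~\ref{thm:tame} is the case $V=0$, $k=0$.

\subsection{Constructing zooms}
Let $\lambda_r$ be the law of $(T^{rs}x)_{s\in\Gamma}$ on $X^\Gamma$. A measure on $X^\Gamma$ is \df{admissible} if it gives measure zero to the box $\{x_s\in E_s\text{ for }s\in S\}$ of every forbidden family. Each $\lambda_r$ with $r\in R$ is admissible. Admissibility is preserved by shifts, mixtures, limits and passing to an absolutely continuous measure. If $\lambda$ is a shift-invariant admissible coupling of copies of $\mu$, then $(X^\Gamma,\lambda)$, with the shift action and the map $x_0$, is a zoom of $X$.

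\begin{lemma}[Limits]\label{lem:limit}
If $X_{n+1}$ is a zoom of $X_n$ for every $n$, then some system is a zoom of all the $X_n$, compatibly with the given maps.
\end{lemma}
\begin{proof}
Let $\pi_{nk}\colon X_n\to X_k$ be the composed maps. Let $\nu_n$ be the coupling on $\prod_kX_k^\Gamma$ in which $x_{k,s}=\pi_{nk}(T^sx)$ for $k\le n$, with $x$ random in $X_n$, and the other coordinates are independent. Any limit point of $(\nu_n)$ is shift-invariant, is admissible on each $X_k^\Gamma$, and satisfies $x_{k,0}=\pi_{k+1,k}(x_{k+1,0})$.
\end{proof}

\begin{lemma}[Lifting]\label{lem:lift}
Let $\rho\colon X'\to X$ be an extension and $\pi\colon X_1\to X$ a zoom. Then some extension of $X_1$ is a zoom of $X'$, in such a way that the two resulting maps to $X$ agree.
\end{lemma}
\begin{proof}
Take a finite $S\subset\Gamma$ and a finite partition of $X$. Choose $x_1\in X_1$ at random, and let $P_s$ be the cell containing $\pi(T^sx_1)$. Almost surely $(P_s)_{s\in S}$ is not forbidden, so there is a least $r\in R$ for which $B=\bigcap_{s\in S}T^{-rs}P_s$ has positive measure. Choose $x'\in X'$ at random conditioned on $\rho(x')\in B$, and put $x'_s=T^{rs}x'$ for all $s\in\Gamma$. The law of $(x'_s)_s$ is admissible for $X'$.

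Let $s\in S$ and $E\subseteq X'$. Given $x_1$, the probability that $x'_s\in E$ is the average of $\E(1_E\mid X)$ over $T^{rs}B\subseteq P_s$. Once $\E(1_E\mid X)$ varies by at most $\epsilon$ on each cell, the unconditional probability is therefore within $\epsilon$ of $\mu'(E)$.

Now let $S$ grow and the partition get finer. Along a subnet we obtain a coupling on $X_1\times(X')^\Gamma$ that is admissible on $(X')^\Gamma$ and satisfies $\rho(x'_s)=\pi(T^sx_1)$ for all $s$. Such couplings form a compact convex set, preserved by $(x_1,(x'_s)_s)\mapsto(T^ax_1,(x'_{s+a})_s)$. By the Markov--Kakutani theorem one of them is invariant. It defines the required system, with the maps $x_1$ and $x_0'$.
\end{proof}

\subsection{The tame factor}

\begin{lemma}\label{lem:tame}
Let $X$ be a $\Gamma$-system.
\begin{itemize}
\item[(i)] Tame maps stay tame on zooms. If every zoom of $X$ has a zoom on which $f$ is tame, then $f$ is tame.
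\item[(ii)] The tame maps are exactly those measurable with respect to a factor $\Tame(X)$, which contains the rational sets. Every zoom of $X$ has a zoom on which all of $\Tame(X)$ is rational.
\item[(iii)] A map on $X$ that is tame on an extension of $X$ is tame on $X$.
\item[(iv)] If a primitive subgroup $W$ acts trivially on $X$, then $\Tame(X)$ is the same for $\Gamma$ and for $\Gamma/W$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is immediate. By persistence and Lemma~\ref{lem:limit}, countably many tame maps can be made rational simultaneously. So the tame sets form a $\sigma$-algebra, which is invariant because each $T^s\colon X\to X$ is a zoom. This gives (ii). Part (iii) follows from Lemma~\ref{lem:lift}.

For (iv), note that a zoom for $\Gamma/W$ is a zoom for $\Gamma$. Conversely, a zoom $X'\to X$ for $\Gamma$ is $W$-invariant by persistence, so it is an extension of a zoom for $\Gamma/W$. Rationality of a $W$-invariant map means the same for both groups. Now apply Lemma~\ref{lem:lift}.
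\end{proof}

Following \cite{A1}, we call $X$ \df{sated} if $\E(f\mid\Tame(X'))=\E(f\mid\Tame(X))$ for every $f\in L^2(X)$ and every extension $X'$ of $X$.

\begin{lemma}\label{lem:sated}
Every system has a sated extension. If $W\le \Gamma$ is primitive, then a sated $\Gamma/W$-system is sated as a $\Gamma$-system.
\end{lemma}
\begin{proof}
The bounded quantity $\|\E(f\mid\Tame(X'))\|_2$ can only increase under extensions. Build a sequence of extensions in which, at each step, this quantity is increased for one function by at least half of the supremum of the possible increments. Arrange that each member of a countable dense subset of $L^2$ of each stage is treated infinitely often. In the inverse limit no increment is possible, so the inverse limit is sated.

Let $X'$ be a $\Gamma$-extension of a sated $\Gamma/W$-system $X$, and let $f\in L^2(X)$. The function $\E(f\mid\Tame(X'))$ is $W$-invariant. By Lemma~\ref{lem:tame}(iii) and (iv) it is tame on the factor $\I(W)$ of $X'$, which is a $\Gamma/W$-extension of $X$. Hence it equals $\E(f\mid\Tame(X))$.
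\end{proof}

\begin{lemma}\label{lem:primitive}
It suffices to prove $\PP(c,k)$ for primitive subgroups.
\end{lemma}
\begin{proof}
Every subgroup contains some $mV$ with $V$ primitive of the same corank. Let $\phi$ have degree at most $k$ along $mV$. Pass to $X\times Z$ and let $E_a=\{z\in a\}$ for $a\in Z/mZ$. The set $\{s:T^sx\in E_a\}$ meets each coset of $V$ in the empty set or in a coset of $mV$. A $\T$-valued polynomial on a coset of $mV$ extends to the coset of $V$ with the same degree, as one sees by lifting its coefficients to $\R$. By Lemma~\ref{lem:selection}, some extension carries functions $\phi_a$ of degree at most $k$ along $V$ with $\phi_a=\phi$ on $E_a$. The sets $E_a$ are rational, so $\phi$ is tame if all the $\phi_a$ are.
\end{proof}

\section{Linear equations with a tame right-hand side}\label{sec:linear}

In this section we prove the following.

\begin{theorem}\label{thm:linear}
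Assume $\PP(c)$. Let $W_1,\dots,W_n\le\Gamma$, $n\ge2$, be such that $W_i+W_j$ has corank at most $c$ whenever $i\ne j$. Suppose that $\phi_i\colon X\to\T$ is $W_i$-invariant and that $\phi_1+\dots+\phi_n$ is tame. Then every $\phi_i$ is tame.
\end{theorem}

For $V\le\Gamma$, let $\Pol_V=\Pol_V(\Theta)$ be the group of measurable functions $\Theta\times Z\to\T$ that are polynomial along some finite-index subgroup of $V$. It depends only on $\Q V$, and $\Pol_V\cap\Pol_{V'}=\Pol_{V+V'}$. The main step is to solve a partial difference equation on $\Theta\times Z$.

\begin{proposition}\label{pr:pde}
Suppose that $\sigma\colon\Theta\times Z\to\T$ is measurable and $\Delta_{w_1}\cdots\Delta_{w_n}\sigma=0$ for all $w_i\in W_i$. Then $\sigma\in\Pol_{W_1}+\dots+\Pol_{W_n}$.
\end{proposition}

\subsection{Vanishing of cohomology}
Let $M$ be a finite sum of groups $\Pol_V$, regarded as depending on $\Theta$. For $v\in\Gamma\setminus\{0\}$, the groups $M(\Theta\times K^p)$, $p\ge0$, form a complex. Suppressing $\theta$, its coboundary is
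\begin{align*}
\delta\psi(h_1,\dots,h_{p+1};z)={}&\psi(h_2,\dots,h_{p+1};z+h_1v)+\sum_{i=1}^p(-1)^i\psi(\dots,h_i+h_{i+1},\dots;z)\\
&+(-1)^{p+1}\psi(h_1,\dots,h_p;z).
\end{align*}
In degree $0$ the kernel of $\delta$ is the group $M^v$ of $v$-invariant elements. We call $M$ \df{acyclic} if the complex is exact in all degrees $p\ge1$, for all $v$ and $\Theta$. We will use repeatedly that translation by $hv$ is continuous in measure, so that identities valid for $h\in\Z$, or for almost every $h\in K$, hold for all $h\in K$.

We need the following facts about the measurable cohomology $H^p(K,\cdot)$ of Polish modules.
\begin{itemize}
\item Short exact sequences of modules give long exact sequences \cite{M}.
\item $H^p(K,\R^n)=0$ for $p\ge1$, for any continuous linear action \cite[Theorem~A]{AM}.
\item For a countable discrete module $D$, the group $H^p(K,D)$ is the usual profinite cohomology \cite[Theorems~B and~C]{AM}. It therefore vanishes for $p\ge3$, and for $p\ge2$ if $D$ is torsion \cite[Chapter~I, \S3]{S}.
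\end{itemize}

\begin{lemma}\label{lem:base}
Each $\Pol_V$ is acyclic.
\end{lemma}
\begin{proof}
Let $\psi\in\Pol_V(\Theta\times K^p)$ be a cocycle, $p\ge1$. Take a homomorphism $\ell\colon\Gamma\to\Z$ with $b=\ell(v)>0$ and extend it to $\ell\colon Z\to K$. Define $t(z)\in K$ by $\ell(z)-bt(z)\in\{0,\dots,b-1\}$. Then $t(z+hv)=t(z)+h$, and $t$ is invariant under $\ker\ell$. For $\tau\in K$ put
\[
\eta(h_1,\dots,h_{p-1};z)=(-1)^p\,\psi\bigl(h_1,\dots,h_{p-1},\tau-t(z)-h_1-\dots-h_{p-1};z\bigr).
\]
Substitute $h_{p+1}=\tau-t(z)-h_1-\dots-h_p$ in the equation $\delta\psi=0$ and use Fubini's theorem. For almost every $\tau$ we get $\delta\eta=\psi$ and $\eta\in\Pol_{V\cap\ker\ell}$.

{\bf Case 1: $v\notin\Q V$.} We can choose $\ell$ to vanish on $V$, and we are done.

{\bf Case 2: $v\in\Q V$ and $p=1$.} Since $\Delta_{hv}\eta=\psi(h;\cdot)$, we have $\eta\in\Pol_{\Z v}$. Hence $\eta\in\Pol_{V\cap\ker\ell}\cap\Pol_{\Z v}=\Pol_V$.

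{\bf Case 3: $v\in\Q V$ and $p\ge2$.} We first note that a measurable function $f\colon K^l\to\T$ that is polynomial along $\Z^l$ is periodic. Indeed, by induction on the degree, its first derivatives are $m\Z^l$-invariant for some $m$. So on each coset of $mK^l$ the function $e(f)$ is an eigenfunction, hence a multiple of a character, and characters of $K^l$ are periodic. A periodic polynomial is constant modulo $\Q$, so $f$ is a constant plus a periodic $\Q/\Z$-valued function.

Let $U=V+\Z v$, let $\overline U$ be its closure in $Z$, and choose $m,N$ with $\fa_{mU}^N\psi=0$. Let $A$ be the Polish group of measurable $f\colon\overline U\to\T$ with $\fa_{mU}^Nf=0$, on which $h\in K$ acts as translation by $hv$. The functions constant on the cosets of $m\overline U$ form a torus $A_0=\R^{n}/\Z^{n}$, where $n=|U/mU|$ and $K$ permutes the coordinates. By the previous paragraph $A/A_0$ is a countable torsion group, and so it is discrete. The facts listed above give $H^p(K,A_0)=H^p(K,A/A_0)=0$. Hence $H^p(K,A)=0$.

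Thus the coboundary map from $A$-valued $(p-1)$-cochains to $A$-valued $p$-cocycles is a continuous surjective homomorphism of Polish groups. It therefore has a Borel right inverse. After choosing a Borel section of $Z\to Z/\overline U$, we may view $\psi$ as a measurable family of $A$-valued $p$-cocycles indexed by $\Theta\times Z/\overline U$. Applying the right inverse gives a primitive of $\psi$ in $\Pol_V$.
\end{proof}

\begin{lemma}\label{lem:distributive}
Let $M=\Pol_{V_1}+\dots+\Pol_{V_k}$. Then
\begin{itemize}
\item[(a)] $M$ is acyclic;
\item[(b)] $M\cap\Pol_{V'}=\Pol_{V_1+V'}+\dots+\Pol_{V_k+V'}$ for every $V'\le\Gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
We induct on $k$. The case $k=1$ is known. Let $M_0=\sum_{j<k}\Pol_{V_j}$ and consider the exact sequence
\[
0\to M_0\cap\Pol_{V_k}\to M_0\oplus\Pol_{V_k}\to M\to0 .
\]
By (b) for $k-1$, its first term is a sum of $k-1$ groups $\Pol_V$. So the first two terms are acyclic. The long exact sequence gives (a), and also $M^v=M_0^v+\Pol_{V_k}^v$. Using (b) for $k-1$ again, we get
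\[
M^v\subseteq M':=\Pol_{V_1+\Z v}+\dots+\Pol_{V_k+\Z v}.
\]

It is enough to prove (b) for $V'=\Z v$, since we can intersect with one generator of $V'$ at a time. Clearly $M'\subseteq M\cap\Pol_{\Z v}$. Let $\phi\in M\cap\Pol_{\Z v}$. After replacing $v$ by a multiple, $\phi$ is polynomial along $\Z v$. We show that $\phi\in M'$ by induction on the degree, for all $\Theta$ at once. In degree $0$ this was just shown. Otherwise $\delta\phi\in M(\Theta\times K)$ has smaller degree, so it lies in $M'(\Theta\times K)$. By (a) applied to $M'$, we have $\delta\phi=\delta\phi'$ for some $\phi'\in M'$. Then $\phi-\phi'\in M^v\subseteq M'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:pde}]
We induct on $n$, for all $\Theta$ at once. The cases $n=1$ and $W_n=0$ are trivial. Let $M=\sum_{i<n}\Pol_{W_i}$ and $v\in W_n\setminus\{0\}$. The function $\delta\sigma$ satisfies the equation for $W_1,\dots,W_{n-1}$, so it lies in $M(\Theta\times K)$. By acyclicity, $\sigma\in M+\Pol_{\Z v}$. Lemma~\ref{lem:distributive}(b) gives $(M+\Pol_{V'})\cap\Pol_{V}\subseteq M+\Pol_{V+V'}$, and hence
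\[
(M+\Pol_V)\cap(M+\Pol_{V'})=M+\Pol_{V+V'}.
\]
Letting $v$ run over a basis of $W_n$ yields $\sigma\in M+\Pol_{W_n}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:linear}}
The hypotheses persist. So by Lemma~\ref{lem:tame}(i) we may assume that $\sigma=\sum_i\phi_i$ is rational. By Lemmas~\ref{lem:odometer} and~\ref{lem:tame}(iii) we may assume that $\sigma$ is defined on a factor $\Theta\times Z$. It satisfies the hypothesis of Proposition~\ref{pr:pde}, so $\sigma=\sum_i\sigma_i$, where $\sigma_i$ is rational and is polynomial along a finite-index subgroup $W_i'\le W_i$.

The functions $\phi_i'=\phi_i-\sigma_i$ have sum zero. Moreover $\fa_i^N\phi_i'=0$ for some $N$, where $\fa_i=\fa_{W_i'}$. Hence, with $\fb_j=\fa_1+\fa_j$, the function $\phi_1'$ is annihilated by
\[
\fa_1^N+\prod_{j>1}\fa_j^N\ \supseteq\ \prod_{j>1}\fb_j^{2N}\ \supseteq\ \bigcap_{j>1}\fb_j^{N'}
\]
for large $N'$. The last inclusion follows by repeated use of the Artin--Rees lemma, which gives $\fb^{N'}\cap J\subseteq\fb^{2N}J$ for ideals $\fb,J$ of $\Z[\Gamma]$ and large $N'$.

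By Pontryagin duality, an element of $\T^\Gamma$ annihilated by $\bigcap_j\fb_j^{N'}$ is a sum of elements annihilated by the individual ideals $\fb_j^{N'}$. By Lemma~\ref{lem:selection}, on some extension $\phi_1'$ is a sum of functions that are polynomial along the groups $W_1'+W_j'$. These are tame by $\PP(c)$. Hence $\phi_1=\phi_1'+\sigma_1$ is tame, and the same holds for every $\phi_i$ by symmetry. \qed

\section{Independence over the tame factor}\label{sec:independence}

We now remove the linearity assumption from Theorem~\ref{thm:linear}.

\begin{theorem}\label{thm:independence}
Assume $\PP(c)$. Let $W_1,\dots,W_n\le\Gamma$ be such that $W_i+W_j$ has corank at most $c$ whenever $i\ne j$. Let $X$ be sated and $\Y=\Tame(X)$. Then
\begin{equation}\label{eq:independence}
\E(f_1\cdots f_n\mid\Y)=\E(f_1\mid\Y)\cdots\E(f_n\mid\Y)
\end{equation}
whenever each $f_i$ is bounded and $W_i$-invariant.
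\end{theorem}

\subsection{Isometric extensions and compact groups}
Let a finitely generated abelian group act on a standard probability space $X$, let $\Y$ be a factor, and let $H$ be a subgroup. An \df{$H$-eigenvector over $\Y$} is a bounded function $\varphi\colon X\to\mathbb C^k$ such that $T^h\varphi=\rho(h,\cdot)\varphi$ for $h\in H$, where $\rho$ is a $\Y$-measurable $U(k)$-valued cocycle. Let $P_H$ be the orthogonal projection onto the closed span of the coordinates of all $H$-eigenvectors. It is the conditional expectation onto a factor containing $\Y$. The Furstenberg--Zimmer dichotomy \cite{Fu,Z}, which holds without ergodicity \cite{EHK,J}, states that for bounded $f$
\begin{equation}\label{eq:FZ}
P_Hf=0\iff\E_{h\in H}\,\|\E(T^hf\cdot\bar f\mid\Y)\|_2^2=0.
\end{equation}
By the mean ergodic theorem, the quantity on the right equals $\|\E(f\otimes\bar f\mid\I(H))\|_2^2$, computed on the relative square $X\times_\Y X$.

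\begin{lemma}\label{lem:projections}
$P_{H'}P_H=P_{H+H'}$.
\end{lemma}
\begin{proof}
Let $\varphi$ be an $H$-eigenvector. We must show that $\psi=(P_{H'}-P_{H+H'})\varphi$ vanishes. It is again an $H$-eigenvector, so $\kappa=\sum_a\psi_a\otimes\bar\psi_a$ is $H$-invariant on $X\times_\Y X$. Since $P_{H+H'}\psi=0$, we get from \eqref{eq:FZ} that
\[
0=\|\E(\kappa\mid\I(H+H'))\|_2^2=\|\E(\kappa\mid\I(H'))\|_2^2=\sum_{a,b}\E_{h\in H'}\|\E(T^h\psi_a\cdot\bar\psi_b\mid\Y)\|_2^2 .
\]
By \eqref{eq:FZ} again, $\psi=P_{H'}\psi=0$.
\end{proof}

\begin{lemma}\label{lem:goursat}
Let $M$ be a proper closed subgroup of a product $L=L_1\times\dots\times L_n$ of compact groups, $n\ge3$. Suppose that $M$ projects onto $L_i\times L_j$ for all $i\ne j$. Then some nonzero continuous homomorphism $L\to\T$ vanishes on $M$.
\end{lemma}
\begin{proof}
Let $\gamma_j(L)$ denote the closed lower central series. Given $g_2,\dots,g_n\in L_1$, choose $m_j\in M$ with first coordinate $g_j$ and trivial $j$th coordinate. The iterated commutator of $m_2,\dots,m_n$ is trivial outside the first coordinate. Hence $M\supseteq\gamma_{n-1}(L_1)$, and by symmetry $M\supseteq\gamma_{n-1}(L)$. If the conclusion failed, then $M\gamma_2(L)=L$. Taking commutators, we would get $M\gamma_j(L)=L$ for all $j$ by induction, and so $M=L$.
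\end{proof}

\subsection{Proof of Theorem~\ref{thm:independence}}
We induct on $n$, the case $n=1$ being trivial. Note that $\E(f_i\mid\Y)$ is $W_i$-invariant.

{\bf Step 1: two subgroups.}
Let $n=2$, $g\in L^\infty(\Y)$ and $u=\E(gf_2\mid\I(W_1))$. By the mean ergodic theorem, $u$ is measurable with respect to $\Y\vee\I(W_2)$. On any zoom on which $\Y$ is rational, $u$ is $W_1$-invariant and is measurable with respect to $\bigvee_m\I(mW_2)$. There it is the limit of the functions $\E(u\mid\I(m!\,W_2))$. These are $(W_1+m!\,W_2)$-invariant, hence tame by $\PP(c)$. So $u$ is tame, that is, $\Y$-measurable. Therefore
\[
\int gf_1f_2=\int f_1u=\int\E(f_1\mid\Y)\,u=\int g\,\E(f_1\mid\Y)f_2,
\]
which gives \eqref{eq:independence}.

From now on $n\ge3$ and $W=W_1+\dots+W_n$. By $\PP(c)$, all $W$-invariant functions are $\Y$-measurable.

{\bf Step 2: reduction to eigenvectors.}
Let $P^i_H$ be the projection $P_H$ for the $\Gamma/W_i$-system $\I(W_i)$ over its factor $\Y\cap\I(W_i)$. Here we use the image of $H$ in $\Gamma/W_i$. Suppose that $P^i_{W_j}f_i=0$ for some $i\ne j$. Let $g\in L^\infty(\Y)$ and $F=g\prod_{l\ne j}f_l$. The induction hypothesis and \eqref{eq:FZ} give
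\[
\|\E(F\mid\I(W_j))\|_2^2=\E_{w\in W_j}\int T^wg\cdot\bar g\prod_{l\ne j}\E(T^wf_l\cdot\bar f_l\mid\Y)=0 .
\]
Hence $\int Ff_j=0$, and both sides of \eqref{eq:independence} vanish.

So in general we may replace $f_i$ by $P^i_{W_j}f_i$. Doing this for all $j\ne i$, and using Lemma~\ref{lem:projections}, we may replace $f_i$ by $P^i_Wf_i$. By linearity and approximation, one function at a time, we may assume that $f_i$ is a coordinate of a $W$-eigenvector $\varphi_i$. Its cocycle $\rho_i$ takes values in some $U(k_i)$, is $\Y$-measurable, and is trivial on $W_i$.

{\bf Step 3: the Mackey group.}
On each orbit, the equations $T^w\Phi_i=\rho_i(w,\cdot)\Phi_i$, $w\in W$, have a $U(k_i)$-valued solution. By Lemma~\ref{lem:selection} they have measurable solutions on some extension, which we may take to be sated. Since $X$ is sated, neither side of \eqref{eq:independence} changes when we pass to this extension. We therefore assume that the $\Phi_i$ are defined on $X$. Each $\Phi_i$ is $W_i$-invariant. The function $\Phi_i^{-1}\varphi_i$ is $W$-invariant, hence $\Y$-measurable. It thus suffices to show that $\Phi_1,\dots,\Phi_n$ are conditionally independent given $\Y$.

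Let $\nu_x$ be the conditional law of $\Phi=(\Phi_1,\dots,\Phi_n)$ given $\Y$, a measure on $\mathbb U=\prod_iU(k_i)$. With $\rho=(\rho_1,\dots,\rho_n)$ we have $\nu_{T^wx}=\rho(w,x)\nu_x$. So $m_x=\Phi(x)^{-1}\nu_x$ is $W$-invariant, hence $\Y$-measurable. This means that $g^{-1}\nu_x=m_x$ for $\nu_x$-almost every $g$, and so for every $g$ in the support of $\nu_x$. Consequently $m_x$ is invariant under left translation by the elements of its support. It is thus the Haar measure of a closed subgroup $M_x\le\mathbb U$.

A compact Lie group has only countably many conjugacy classes of closed subgroups \cite[1.7.27]{P}. Let $E$ be the $W$-invariant set on which $M_x$ belongs to a given class, and suppose that $E$ has positive measure. Multiply $\Phi$ on the right by a suitable Borel function of $m_x$. This function is $W$-invariant, so the properties above are unaffected, and we can arrange that $M_x$ equals a fixed group $M$ on $E$. Thus on $E$, the conditional law of $\Phi$ is uniform on a left coset of $M$. Let $L_i$ be the $i$th projection of $M$. It remains to show that $M=\prod_iL_i$.

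{\bf Step 4: a linear equation.}
By Step 1, $M$ projects onto each $L_i\times L_j$. Suppose that $M\ne\prod_iL_i$. Lemma~\ref{lem:goursat} gives continuous homomorphisms $\chi_i\colon L_i\to\T$, not all zero, whose sum vanishes on $M$.

On $E$, the coset $\Phi_iL_i$ is $\Y$-measurable and $W_i$-invariant. Choose a representative $a_i$ as a Borel function of this coset. Put $\phi_i=\chi_i(a_i^{-1}\Phi_i)$ on $E$, and $\phi_i=0$ elsewhere. Then $\phi_i$ is $W_i$-invariant and $\sum_i\phi_i$ is $\Y$-measurable. By Theorem~\ref{thm:linear}, each $\phi_i$ is $\Y$-measurable. But on $E$, the element $a_i^{-1}\Phi_i$ is conditionally uniform in $L_i$. So every $\chi_i$ is zero, a contradiction. \qed

\section{Tameness of invariant functions}\label{sec:invariant}

In this section we raise the corank by one.

\begin{theorem}\label{thm:invariant}
For every $c\ge0$, $\PP(c-1)$ implies $\PP(c,0)$.
\end{theorem}

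\subsection{The Furstenberg joining}
Let $X$ be a $\Gamma$-system. Fix a limit point $\lambda$ of the couplings $\frac1J\sum_{j<J}\lambda_{1+qj}$ as $J\to\infty$. It is admissible and shift-invariant. We write $N_{\mathrm{sh}}$ for the resulting zoom of $X$.

The measure $\lambda$ is also invariant under the action of $\Gamma\times\Z$ given by
\[
(a,t)\cdot(x_s)_s=(T^{a+qts}x_s)_s ,
\]
because $(a,t)$ maps $\lambda_r$ to $\lambda_{r+qt}$. We write $N$ for this $(\Gamma\times\Z)$-system. Put $e_s=(-qs,1)$. The coordinate $x_s\colon N\to X$ is a factor map, where $\Gamma\times\Z$ acts on $X$ through the surjection $(a,t)\mapsto a+qts$, whose kernel is $\Z e_s$.

\subsection{Proof of Theorem~\ref{thm:invariant}}
By Lemmas~\ref{lem:primitive} and~\ref{lem:tame}(iii),(iv), it suffices to show that every map on a $\Z^c$-system is tame. This is trivial for $c=0$. For $c\ge1$, it suffices to show that every $\Z^c$-system $X$ has a zoom whose map to $X$ is rational. We may assume that $X$ is sated. Let $\Y=\Tame(X)$.

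For $s\ne s'$ the group $\Z e_s+\Z e_{s'}$ has corank $c-1$ in $\Z^c\times\Z$. Apply Theorem~\ref{thm:independence} to a sated extension of $N$, and use Lemma~\ref{lem:sated} for each coordinate. We obtain
\[
\lambda(x_s\in E_s\text{ for }s\in S)=\int\prod_{s\in S}\E(1_{E_s}\mid\Y)(x_s)\,d\lambda .
\]
Write $E^+=\{\E(1_E\mid\Y)>0\}$. Let $(E_s)_{s\in S}$ be forbidden in $X$. Applying the identity at the positions $rs$ gives $\lambda(x_{rs}\in E_s^+\text{ for }s\in S)=0$ for all $r\in R$. In other words, $(E_s^+)_{s\in S}$ is forbidden in $N_{\mathrm{sh}}$.

Let $X_1$ be a zoom of $N_{\mathrm{sh}}$ on which $\Y$ is rational. Let $Y$ be a standard model of $\Y$, and let $y\colon X_1\to Y$ be the resulting map. Choose a Borel map $\beta\colon Y\times[0,1]\to X$ such that $\beta(y,\cdot)$ sends Lebesgue measure to the conditional measure of $\mu$ over $y$. Let $\Z^c$ act trivially on $[0,1]$, and define
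\[
\pi\colon X_1\times[0,1]\to X,\qquad\pi(x_1,u)=\beta(y(x_1),u).
\]
This map is measure-preserving and rational. Up to null sets, $\pi^{-1}E\subseteq\{y\in E^+\}$ for every $E$. By the previous paragraph, $\pi$ is a zoom. \qed

\section{Tameness of polynomials}\label{sec:poly}

We complete the induction by raising the degree.

\begin{theorem}\label{thm:poly}
Let $c\ge0$ and $k\ge1$. Then $\PP(c-1)$ and $\PP(c,k-1)$ together imply $\PP(c,k)$.
\end{theorem}

We assume $\PP(c-1)$ throughout this section.

\subsection{Box seminorms}
Put $D_hf=T^hf\cdot\bar f$. For a list $\HH=(H_1,\dots,H_l)$ of subgroups of $\Gamma$, the box seminorm of $f\in L^\infty(X)$ is defined by
\[
\|f\|_{H_1}=\|\E(f\mid\I(H_1))\|_2,\qquad
\|f\|_{H_1,\dots,H_l}^{2^l}=\E_{h\in H_l}\|D_hf\|_{H_1,\dots,H_{l-1}}^{2^{l-1}} .
\]
We use the following facts from \cite{H,TZ}.
\begin{itemize}
\item The seminorm does not depend on the order of the list, and the iterated limit that defines it may be replaced by a joint limit.
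\item There is a factor $\mathcal Z_\HH(X)$ such that $\|f\|_\HH=0$ if and only if $\E(f\mid\mathcal Z_\HH)=0$.
\item (Concatenation, \cite[Theorem~1.16]{TZ}.) For lists $\HH=(H_i)_i$ and $\HH'=(H'_j)_j$ we have $\mathcal Z_\HH\cap\mathcal Z_{\HH'}\subseteq\mathcal Z_{(H_i+H'_j)_{i,j}}$.
\end{itemize}

\begin{lemma}\label{lem:box}
Let $X$ be sated, and let all groups in $\HH$ have corank at most $c-1$. If $\|f\|_\HH>0$, then $\E(f\mid\Tame(X))\ne0$.
\end{lemma}
\begin{proof}
Average the laws of $(T^{\omega\cdot h}x)_{\omega\in\{0,1\}^l}$ over $h$ in F\o lner sets of $H_1\times\dots\times H_l$, and take a limit point. This gives a system for $\Gamma'=\Gamma\times H_1\times\dots\times H_l$, in which $(a,h)$ acts on the coordinate $\omega$ by $T^{a+\omega\cdot h}$. On this system, $\|f\|_\HH^{2^l}$ is the integral of a product of the functions $f(x_\omega)$ and their conjugates.

Let $W_\omega$ be the kernel of $(a,h)\mapsto a+\omega\cdot h$. If $\omega_j\ne\omega'_j$, then the image of $W_{\omega'}$ in $\Gamma'/W_\omega=\Gamma$ contains $H_j$. So $W_\omega+W_{\omega'}$ has corank at most $c-1$. Apply Theorem~\ref{thm:independence} to a sated extension, and then Lemma~\ref{lem:sated}.
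\end{proof}

An \df{$H$-phase of degree $j$} is a function $g\,e(\psi)$, where $g$ is $H$-invariant, $|g|\le1$, and $\psi$ has degree at most $j$ along $H$.

\begin{lemma}\label{lem:phases}
Let $X$ be sated, and let $F_i$ be an $H_i$-phase for $0\le i\le l$. Suppose that $H_0+H_i$ has corank at most $c-1$ for every $i\ge1$. If $\int F_0F_1\cdots F_l\ne0$, then $\E(F_0\mid\Tame(X))\ne0$.
\end{lemma}
\begin{proof}
The case $l=0$ is trivial. Let $F_i$ have degree $j_i$, and let $\HH$ list each $H_i$, $i\ge1$, exactly $j_i+1$ times. We claim that for bounded $f$,
\begin{equation}\label{eq:vdC}
\Bigl|\int fF_1\cdots F_l\Bigr|\le\|f\|_\HH .
\end{equation}
This is clear if $\HH$ has length one. Otherwise let $G=fF_1\cdots F_l$ if $j_1\ge1$, and $G=fF_2\cdots F_l$ if $j_1=0$. The square of the left-hand side of \eqref{eq:vdC} is at most
\[
\|\E(G\mid\I(H_1))\|_2^2=\E_{h\in H_1}\int D_hG .
\]
Each $D_hF_i$ is an $H_i$-phase of degree $j_i$. If $j_1\ge1$, then $D_hF_1$ has degree $j_1-1$. So \eqref{eq:vdC} follows from H\"older's inequality by induction on the length of $\HH$.

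Let $\HH_0$ list $H_0$ exactly $j_0+1$ times. By \eqref{eq:vdC} for the single phase $\bar F_0$, the function $F_0$ is orthogonal to every $f$ with $\|f\|_{\HH_0}=0$. So $F_0$ lives on the factor $X_0=\mathcal Z_{\HH_0}(X)$. Seminorms are unchanged on passing to a factor, so $\mathcal Z_{\HH_0}(X_0)=X_0$. Concatenation in $X_0$ gives $\mathcal Z_\HH(X_0)\subseteq\mathcal Z_{\HH'}(X_0)$, where $\HH'$ is a list of groups $H_0+H_i$ with $i\ge1$. By \eqref{eq:vdC} we have $\|F_0\|_\HH>0$. Hence $\|F_0\|_{\HH'}>0$, and Lemma~\ref{lem:box} applies.
\end{proof}

\subsection{Making the leading coefficient torsion}
Let $V\le\Gamma$ be primitive of corank $c$, let $\phi\colon X\to\T$ have degree at most $k$ along $V$, and fix $v_1,\dots,v_k\in V$. For a zoom $X'$ of $X$, put
\[
\alpha_{X'}=\Delta_{v_1}\cdots\Delta_{v_k}\phi,
\]
where the derivatives are taken in $X'$. This function is $V$-invariant, and in general it is not the pull-back of $\alpha_X$. However, $\Delta_{rv_1}\cdots\Delta_{rv_k}\phi=r^k\alpha_X$ on $X$. So by persistence, $m\alpha_{X'}=0$ on the pull-back of $\{m\alpha_X=0\}$. The measure $\tau(X')$ of the set where $\alpha_{X'}$ is torsion therefore never decreases under zooms.

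\begin{lemma}\label{lem:increment}
If $\tau(X)<1$, then $\tau(X')>\tau(X)$ for some zoom $X'$ of $X$.
\end{lemma}
\begin{proof}
Let $\alpha=\alpha_X$, and let $B$ be the set where $\alpha$ is not torsion. On the system $N$ of Section~\ref{sec:invariant}, define
\[
\psi_s=\sum_{\omega\in\{0,1\}^k}(-1)^{k-|\omega|}\phi(x_{s+\omega_1v_1+\dots+\omega_kv_k}),\qquad H_s=(V\times\{0\})+\Z e_s .
\]
Under $\lambda_r$ we have $T^{te_s}\psi_s=(r+qt)^k\alpha(x_s)$. Hence the following closed relations hold under each $\lambda_r$, and so under $\lambda$.
\begin{itemize}
\item The function $\psi_s$ is invariant under $V\times\{0\}$ and has degree at most $k$ along $H_s$.
\item If $g$ is $V$-invariant, then $g(x_s)$ is $H_s$-invariant.
\item For such $g$, both $g(x_s)$ and $\psi_s$ depend only on $s$ modulo $V$.
\end{itemize}
In the same way we get
\begin{equation}\label{eq:leading}
\Delta_{e_0}^k\psi_0=k!\,q^k\,\Delta_{(v_1,0)}\cdots\Delta_{(v_k,0)}\bigl(\phi(x_0)\bigr).
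\end{equation}
Dilating all the steps by $r$ multiplies both sides of \eqref{eq:leading} by $r^k$. So \eqref{eq:leading} persists on zooms of $N$. Note also that $H_0+H_s$ has corank $c-1$ when $s\notin V$.

{\bf Case 1.} Suppose that
\[
\int\prod_{s\in S}g_s(x_s)\,e(a_s\psi_s)\,d\lambda\ne0
\]
for some finite set $S$ of elements that are distinct modulo $V$, some integers $a_s$ and some $V$-invariant functions $|g_s|\le1$, where for at least one $s$ we have $a_s\ne0$ and $g_s$ is supported in $B$. By shift-invariance we may take this $s$ to be $0$.

Apply Lemma~\ref{lem:phases} on a sated extension of $N$. It shows that $F=g_0(x_0)e(a_0\psi_0)$ correlates with a tame function. So on some zoom $N'$ of $N$, the function $F$ correlates with a rational function. Hence $\E(F\mid\I(\Z me_0))\ne0$ on $N'$ for some $m\ge1$.

By the ergodic theorem there is a set of positive measure, contained in $\{x_0\in B\}$, on which the sequence $t\mapsto e(a_0T^{tme_0}\psi_0)$ has nonzero mean. This sequence is the exponential of a polynomial of degree at most $k$. By Weyl's theorem, $\Delta_{e_0}^k\psi_0$ is torsion on this set. Let $X'$ be $N'$ with the action of $\Gamma\times\{0\}$. It is a zoom of $X$ through the map $x_0$. By \eqref{eq:leading}, $\alpha_{X'}$ is torsion on a subset of $\{x_0\in B\}$ of positive measure. Thus $\tau(X')>\tau(X)$.

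{\bf Case 2.} Suppose that all these integrals vanish. Let $\mathcal G$ be the $\sigma$-algebra generated by the $V$-invariant functions of all the coordinates. Let $S$ be finite, with elements distinct modulo $V$. Then, given $\mathcal G$, the variables $\psi_s$ with $s\in S$ and $x_s\in B$ are independent and uniform in $\T$. For $0<\epsilon<1/2$ put
\[
w=\prod_{s\in S}\Bigl(1_{x_s\notin B}+1_{x_s\in B}\,\frac{1_{\|\psi_s\|_\T\le\epsilon}}{2\epsilon}\Bigr).
\]
Then $\E(w\mid\mathcal G)=1$, and $w$ is invariant under $V\times\{0\}$. So for $f\in L^\infty(X)$ and $u\in\Gamma$,
\[
\int f(x_u)\,w\,d\lambda=\int\E(f\mid\I(V))(x_u)\,w\,d\lambda=\int f\,d\mu .
\]
Thus $w\lambda$ is an admissible coupling.

Let $S$ exhaust a transversal of $V$ and let $\epsilon\to0$. A limit point is an admissible coupling in which, for every $s\in\Gamma$, we have $\psi_s=0$ whenever $x_s\in B$. These couplings form a compact convex shift-invariant set, so one of them is shift-invariant. It defines a zoom $X'$ of $X$, on which $\alpha_{X'}=\psi_0$ vanishes over $B$. Hence $\tau(X')=1$.
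\end{proof}

\subsection{Proof of Theorem~\ref{thm:poly}}
By Lemma~\ref{lem:primitive} and $\PP(c-1)$, we may take $V$ and $\phi$ as in the previous subsection. Let $X_1$ be any zoom of $X$. Choose successive zooms so that $\tau(X_{n+1})$ is within $1/n$ of the supremum of $\tau$ over all zooms of $X_n$. Let $X_\infty$ be given by Lemma~\ref{lem:limit}. No zoom of $X_\infty$ increases $\tau$, so $\tau(X_\infty)=1$ by Lemma~\ref{lem:increment}.

Repeat this for each of the finitely many tuples $(v_1,\dots,v_k)$ from a basis of $V$. We reach a zoom of $X_1$ on which all the derivatives $\Delta_{v_1}\cdots\Delta_{v_k}\phi$ are torsion almost everywhere. Let $E_m$ be the $V$-invariant set on which $m$ annihilates all of them. The function $1_{E_m}\phi$ has degree at most $k-1$ along $mV$, so it is tame by $\PP(c,k-1)$. The sets $E_{m!}$ increase to the whole space. Hence $\phi$ is tame on this zoom, and Lemma~\ref{lem:tame}(i) completes the proof. \qed

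\section{Proofs of the main results}\label{sec:final}

\subsection{Recurrence}
By Theorems~\ref{thm:invariant} and~\ref{thm:poly} and induction, $\PP(c)$ holds for every $c$. This proves Theorem~\ref{thm:tame}.

\begin{proof}[Proof of Theorem~\ref{thm:recurrence}]
The identity map of $X$ is tame, so $X$ has a zoom whose map to $X$ is rational. By Lemma~\ref{lem:odometer}, there is a zoom of the form $\pi\colon\Theta\times K^d\to X$. For a forbidden family $(E_s)_{s\in S}$, the function
\[
r\mapsto\int\prod_{s\in S}1_{E_s}\bigl(\pi(\theta,z+rs)\bigr)\,d\theta\,dz
\]
is continuous on $K$ and vanishes on $R$. Write $K=\Z_q\times K'$. By the Chinese remainder theorem, $(1,0)$ lies in the closure of $R$, so the function vanishes at $(1,0)$. Absorbing $(K')^d$ into $\Theta$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coloring}]
Let $X\subseteq\Sigma^{\Z^d}$ be the orbit closure of $\chi$, with any invariant probability measure, and let $\pi$ be as in Theorem~\ref{thm:recurrence}. Put $\hat\chi_\theta(z)=\pi(\theta,z)(0)$. Suppose that a finite pattern $(\sigma_s)_{s\in S}$ is not of the form $(\chi(x+rs))_{s\in S}$ with $x\in\Z^d$ and $r\in R$. Then the sets $E_s=\{y\in X:y(0)=\sigma_s\}$ form a forbidden family. So $(\hat\chi_\theta(z+s))_{s\in S}$ differs from this pattern for almost every $(\theta,z)$. There are countably many finite patterns, so by Fubini's theorem $\hat\chi_\theta$ works for almost every $\theta$.
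\end{proof}

\subsection{Tilings}
A Borel subset of $\Z_q^d$ can be approximated in measure by clopen sets. By the pointwise ergodic theorem, it follows that the coloring $s\mapsto\hat\chi(z+s)$ is limit-periodic for almost every $z$.

\begin{proof}[Proof of Theorem~\ref{thm:tiling}]
Let $F\oplus A=\Z^d$ and $q=|F|$. By the dilation lemma \cite[Proposition~3.1]{B}, we have $rF\oplus A=\Z^d$ for every $r\in R$. Apply Theorem~\ref{thm:coloring} to $\chi=1_A$, and write $\hat\chi=1_E$. For almost every $z$ there are $x\in\Z^d$ and $r\in R$ with
\[
\sum_{f\in F}1_E(z-f)=\sum_{f\in F}1_A(x-rf)=1 .
\]
Thus $F\oplus E=\Z_q^d$ up to null sets, and almost every $A_z$ is a limit-periodic tiling. By the ergodic theorem, for almost every $z$ and all $h$, the density of $A_z\cap(A_z-h)$ is the measure of $E\cap(E-h)$. So the diffraction measure is $\sum_\xi|\widehat{1_E}(\xi)|^2\delta_\xi$, where $\xi$ runs over the dual group $\Z[1/q]^d/\Z^d$ of $\Z_q^d$.
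\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:systems}]
Write $G=\Z^d\times G_0$. Choose $\ell\ge1$ such that $\ell G_0=0$ and all the $g_j$ are $\ell G$-periodic. Let $C\ge\max_j\|f_j\|_1$ be an integer and put $q=\ell\cdot C!$. For $f=f_j$ and $g=g_j$, let $f^{(r)}$ be the push-forward of $f$ under multiplication by $r$.

We first recall the proof of the dilation lemma (cf.\ \cite[Lemma~3.1]{GT1}), which states here that $f^{(r)}*1_A=g$ for $r\in R$. Let $u\in\ell G$ and $b=\Delta_u1_A$, so that $f*b=0$. For a prime $p>C$ we have $f^{(p)}*b\equiv f^{*p}*b=0\pmod p$ and $|f^{(p)}*b|\le C$. Hence $f^{(p)}*b=0$. Iterating over the prime factors of $r\in R$ shows that $f^{(r)}*1_A$ is $\ell G$-periodic. Let $\bar a$ be a limit point of the averages of $1_A$ along $\ell G$. Then $f^{(r)}*1_A=f^{(r)}*\bar a=f*\bar a=g$.

Now color $x\in\Z^d$ by the pair $(A_x,\,x\bmod\ell)$, where $A_x\subseteq G_0$ is the fiber of $A$ over $x$. Theorem~\ref{thm:coloring} gives a limit-periodic coloring all of whose finite patterns are dilated patterns of this one. Translate it so that its second component vanishes at the origin. Its first component defines a limit-periodic set $A'\subseteq G$. On any given finite subset of $G$ we have $1_{A'}(y)=1_A(x+ry)$, for some $x\in\ell\Z^d$ and $r\in R$. Therefore
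\[
f*1_{A'}(y)=f^{(r)}*1_A(x+ry)=g(x+ry)=g(y)
\]
for every $y\in G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:euclid}]
Suppose first that $\Omega$ has a tiling inside a lattice, which we may take to be $\Z^d$. A set $A\subseteq\Z^d$ is a tiling by $\Omega$ if and only if $F_x\oplus A=\Z^d$ for almost every $x\in[0,1)^d$, where $F_x=\{s\in\Z^d:x+s\in\Omega\}$. Since $\Omega$ is bounded, there are only finitely many different sets $F_x$, and Theorem~\ref{thm:systems} applies.

In the other case we may rescale so that $\Omega=F+[0,1)^d$ with $F\subset\Z^d$. Let $A$ be a tiling of $\R^d$ by $\Omega$. For almost every $x$, each point of $x+\Z^d$ is covered exactly once. The translate $\Omega+a$ meets $x+\Z^d$ in $x+F+\lceil a-x\rceil$, where the ceiling is taken in each coordinate. Hence $F$ tiles $\Z^d$. Any limit-periodic tiling given by Theorem~\ref{thm:tiling} is also a tiling of $\R^d$ by $\Omega$.
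\end{proof}

\end{document}
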